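\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bB}{\mathbf B}
\newcommand{\bA}{\mathbf A}\newcommand{\bN}{\mathbf N}\newcommand{\bX}{\mathbf X}
\newcommand{\bC}{\mathbf C}\newcommand{\bZ}{\mathbf Z}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}\newcommand{\TT}{\mathbb T}\newcommand{\VV}{\mathbb V}
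\newcommand{\Or}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}\newcommand{\h}{\mathrm H}\newcommand{\m}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\U}{\mathrm U}\newcommand{\SO}{\mathrm{SO}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bl}{{\boldsymbol\ell}}\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\AJ}{AJ}

\begin{document}

\title{Euler systems for arbitrary special cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cai, Fan and Lai extend a special cycle to a tame Euler system when its homogeneous space is spherical and the smaller group has a suitable character to $\U(1)$. We remove both hypotheses, replacing ring class fields by the covers of the Shimura variety given by diamond operators. The new classes still control Selmer groups. When there is no character, as for Kudla's cycles on orthogonal Shimura varieties, we prove a rank one theorem under hypotheses on the cohomology of the covers. When there is a character, we need no such hypotheses, and we obtain the rank one theorem for twisted Friedberg--Jacquet cycles at every prime $p$ where the Galois representation is irreducible.
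\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A special cycle on a Shimura variety is expected to have a non-zero Abel--Jacobi class only when the Selmer group containing this class has rank one. Following Kolyvagin, one tries to prove this by extending the cycle to an Euler system over ring class fields. These fields come from a character $\nu:\bH\to\U(1)$ of the subgroup $\bH\subseteq\bG$ defining the cycle.

Cai, Fan and Lai \cite[Theorem 1.1]{CFL} constructed the tame part of such a system when $\bH\backslash\bG$ is spherical (strongly tempered or of Friedberg--Jacquet type) and $\nu$ is combinatorially trivial. They point out two limits of the theory. It produces nothing if $\bH$ has no such character. Moreover, in their new example, the twisted Friedberg--Jacquet cycle, the Galois representation is reducible and the bound on the Selmer group is left open \cite[Remarks 1.2 and 1.10]{CFL}.

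In this paper we prove tame norm relations for every pair $\bH\subseteq\bG$. The role of $\nu$ is played by a character of a Borel subgroup of $\bG$, which always exists. We then give a descent argument adapted to these relations. Table~\ref{tab} lists some of the pairs covered.

\begin{table}[ht]
\centering
\begin{tabular}{l|l|l|c|c}
$\bG$&$\bH$&Cycle&Spherical&$\nu$ exists\\\hline
Inner form of $\U(2n)$&$\Res\U(n)$&Twisted Friedberg--Jacquet&yes&yes\\
$\SO(2n+1)$&$\U(n)$&Cornut \cite{Cor}&yes&yes\\\hline
$\SO(n)\times\SO(n+1)$, $n\geq3$&$\SO(n)$&Diagonal&yes&no\\
$\SO(2n+1)$, $n\geq2$&$\SO(n+1)$&Kudla&no&no
\end{tabular}
\caption{Some special cycles in the arithmetic middle dimension}\label{tab}
\end{table}

\subsection{Main result}
Let $F$ be a totally real field. Let $\bH\hookrightarrow\bG$ be connected reductive groups over $F$ underlying an embedding of Shimura data of codimension $d$. We assume that the rational points of both centres are discrete in the finite ad\`elic points, as they are for unitary and for semisimple groups. Fix a number field $E\supseteq F$. We take canonical models over finite extensions of $E$ and regard them as $E$-schemes.

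Let $p$ be any prime, and let $\Or$ be the ring of integers of a finite extension $L/\Q_p$, which we enlarge when needed. Let $\LL$ be the $d$-th Tate twist of the $\Or$-local system attached to an algebraic representation with a chosen $\bH$-invariant vector. The basic case is $\LL=\Or(d)$.

Let $F_1/F$ be a sufficiently large finite Galois extension, and let $\bA\subseteq\bB$ be a split maximal torus and a Borel subgroup of $\bG$ over $F_1$. Let $S$ be a finite set of places, containing those above $p\infty$, outside which $F_1$ is unramified and $(\bG,\bB,\bA)$ has good reduction. Let $Y$ be the Shimura variety of $\bG$ with a neat level at $S$ and hyperspecial level elsewhere. Write $\mathscr L$ for the set of places $\ell\notin S$ which split completely in $F_1$, and choose any place of $F_1$ above each of them.

Fix $\omega\in X^*(\bA)$. For $\ell\in\mathscr L$ with residue field $\F_\ell$, let $K_0(\ell)$ be the Iwahori subgroup attached to $\bB$, and put
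\[
K_1(\ell)=\ker\big(K_0(\ell)\to\bB(\F_\ell)\xrightarrow{\ \omega\ }\F_\ell^\times\big).
\]
For a square-free product $\m$ of places in $\mathscr L$, let $Y_1(\m)$ be the cover of $Y$ with level $K_1$ at the places dividing $\m$. Let $\pr:Y_{1,0}(\m,\ell)\to Y_1(\m)$ be the further cover with level $K_0(\ell)$. Each $\theta\in X_*(\bA)$ defines an invertible Hecke operator $U_{\ell,\theta}$ at level $K_0(\ell)$, see \S\ref{ss:Jacquet}.

\begin{theorem}\label{thm:main}
There is an integer $n_0\geq1$, depending only on $(\bG,\bH)$, with the following property. For every $\omega\in n_0X^*(\bA)$ there are a finite multiset $\Theta$ of cocharacters $\theta$ with $\langle\omega,\theta\rangle\neq0$, and classes
\[
z_\m\in\h^{2d}_{\mathrm{cont}}(Y_1(\m),\LL),
\]
such that $z_1$ is the class of the special cycle and, for all $\ell\in\mathscr L$ not dividing $\m$,
\[
\Tr^{Y_1(\m\ell)}_{Y_{1,0}(\m,\ell)}z_{\m\ell}=\cE_\ell\cdot\pr^*z_\m,\qquad \cE_\ell=\prod_{\theta\in\Theta}(1-U_{\ell,\theta}).
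\]
\end{theorem}

\begin{remark}
If $\nu$ exists, one can apply the theorem to $\bH\hookrightarrow\bG\times\U(1)$ with $\omega$ a power of the second projection. The covers are then base changes to anticyclotomic fields, as in \cite{CFL}. In the cases treated there, their Euler factor is sharper than ours, which may have repeated factors. This will cost us nothing, because we only use places where the Euler factor stays away from zero.
\end{remark}

\subsection{Arithmetic applications}\label{ss:app}
Suppose now that $m:=\dim Y=2d-1$ and that $F_1\supseteq E(\mu_{p^3})$. The cyclotomic character $\varepsilon$ has a square root $\varepsilon^{1/2}:\Gal_{F_1}\to1+2p\Z_p$, which we use to normalize the Satake isomorphisms at $\mathscr L$. A Galois representation is called \emph{pure of weight $w$} if it is unramified outside $S$, de Rham above $p$, and its Weil--Deligne representation at every finite place is pure of weight $w$.

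Let $\TT$ be the Hecke algebra over $\Or$ away from $S$. We fix the following data.
\begin{itemize}
\item[--] A homomorphism $\phi:\TT\to\Or$ which does not occur in $\h^{m+1}(Y_{\bar E},\LL)\otimes L$.
\item[--] A continuous homomorphism $\rho:\Gal_{F_1}\to\wh G(L)$, unramified outside $S$ and with reductive Zariski closure, whose Frobenius classes above $\mathscr L$ give the Satake parameters of $\phi$.
\item[--] An absolutely irreducible $\Gal_E$-quotient $V$ of $\h^m(Y_{\bar E},\LL)\otimes_{\TT,\phi}L$, pure of weight $-1$.
\end{itemize}
Choose $t_0\in\TT$ which kills $\h^{m+1}(Y_{\bar E},\LL)$ and has $\phi(t_0)\neq0$. The Abel--Jacobi class of $t_0z_1$, divided by $\phi(t_0)$, projects to a class $c\in\h^1_f(E,V)$ which does not depend on $t_0$.

\begin{theorem}\label{thm:nochar}
Suppose that $E=F$, that $\bG$ is semisimple, that $V\simeq V^*(1)$, and that $\rho$ has Zariski dense image. Under Assumption~\ref{ass},
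\[
c\neq0\implies\dim\h^1_f(F,V)=1.
\]
\end{theorem}

No further condition is placed on $\bH$, and Assumption~\ref{ass} concerns $\bG$ alone. It consists of consequences of Kottwitz's conjecture with local--global compatibility, together with a weak form of torsion vanishing. If there is a character, the assumption is not needed and $V$ can be any constituent.

\begin{theorem}\label{thm:char}
Suppose that $E/F$ is a CM extension, and that $\nu:\bH\to\U(1)_{E/F}$ induces the Shimura datum with reflex norm $z\mapsto(z/\bar z)^{\pm1}$. Let $\Theta$ be the multiset attached to $\bH\hookrightarrow\bG\times\U(1)$ and to the $n_0$-th power of the second projection. Assume the following.
\begin{enumerate}
\item Each absolutely irreducible constituent $U$ of $\Ind_E^FV$ satisfies $U\simeq U^*(1)$.
\item Some $\sigma\in\Gal_{F_1(\mu_{p^\infty})}$ has no eigenvalue $1$ on $V$, and $\theta(\chi,1)\neq1$ for all $\theta\in\Theta$ and all $\chi\in\wh A$ conjugate to the semisimple part of $\rho(\sigma)$.
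\end{enumerate}
If $c\neq0$, then $\dim\h^1_f(E,V)=1$.
\end{theorem}

Compared with \cite[Theorem 1.9]{CFL}, the variety need not be spherical, the full Galois representation need not be irreducible, and no element with one-dimensional coinvariants is required.

\subsection{Example: twisted Friedberg--Jacquet cycles}\label{ss:FJ}
We recall the setting of \cite[\S1.2]{CFL}, whose fields $F_0,F,F'$ are our $F,E_1,E$. Let $E\neq E_1$ be CM extensions of $F$, let $E_0$ be the maximal real subfield of $EE_1$, and let $\eta_1$ be the quadratic character of $E_1/F$. The group $\bG$ is the unitary group of a division algebra of degree $2n$ over $E_1$, of signature $(1,2n-1)$ at one real place and definite at the others. The subgroup $\bH$ is the centralizer of $EE_1$, which is the restriction of scalars of a unitary group in $n$ variables over $E_0$. The character is $\nu=\mathrm N_{EE_1/E}\circ\mathrm{Nrd}$.

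Let $\pi$ be a regular algebraic automorphic representation of $\GL_{2n}(\mathbb A_F)$ of symplectic type, with cuspidal base change to $E_1$. Normalize its Galois representation by $V_\pi\simeq V_\pi^*(1)$. As in \cite[\S4.4.3]{CFL}, a projection from the $\pi$-part of the middle cohomology to $V_\pi$ takes the special cycle to a class in
\[
\h^1(EE_1,V_\pi)=\h^1(E,V_\pi)\oplus\h^1(E,V_\pi\otimes\eta_1).
\]

\begin{cor}\label{cor:FJ}
Let $p$ be any prime such that $V_\pi|_{\Gal_E}$ is absolutely irreducible, and let $V$ be $V_\pi$ or $V_\pi\otimes\eta_1$. If the cycle class has a non-zero component in $\h^1(E,V)$, then $\dim\h^1_f(E,V)=1$.
\end{cor}

\subsection{Idea of proof}
The norm relations are local. Functions on $\bH\backslash\bG$ of Iwahori level are described by a Jacquet module, which we filter by $\bB$-stable strata. On each stratum, either the diamond operators act freely or some $U_{\ell,\theta}$ acts trivially modulo traces.

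For the descent, we let $\ell$ run through places whose norms tend to $1$ in $\Z_p$. The cover $Y_1(\ell)$ produces a first order deformation of $V$ ramified at $\ell$, and the norm relation says that $c$ deforms along with it. We pair the deformed class with another Selmer class $y$, and compare two Frobenius elements which differ by a commutator. This gives a bilinear identity between $c$ and $y$, which forces them to be proportional. For Corollary~\ref{cor:FJ} the argument has to be applied twice.

\subsection{Related works}
\subsubsection{Norm relations}
Tame relations over abelian extensions are also proved in \cite{Bou,GS,LS,Shah,Zhao}, and \cite{Shah} includes some non-spherical pairs. Loeffler \cite{Loe} uses open orbits to obtain relations in the wild direction. The filtration of the Jacquet module by Borel orbits is used by Sakellaridis \cite{Sak}.

\subsubsection{Descent}
Our covers are those of Taylor--Wiles \cite{TW}, and the deformation we extract is a derived Hecke operator in the sense of \cite{HV}. We avoid residual hypotheses by working up to bounded torsion as Newton--Thorne do \cite{NT}, and Lemma~\ref{lem:adjoint} is a version of their vanishing theorem. Patched Galois cohomology is taken from Sweeting \cite{Swe}. Bockstein maps at places with invertible Euler factor, together with commutators, are used for cyclotomic Euler systems by Xu \cite{Xu}, who attributes the technique to Fan--Wan and to a manuscript of OpenAI. A different route to rank one theorems, for particular cycles, is arithmetic level raising \cite{Liu16,LTXZZ,Wang}.

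\subsubsection{Remaining conditions}
Theorem~\ref{thm:nochar} is conditional. In particular, we have not verified Assumption~\ref{ass} for orthogonal groups of higher rank; see Remark~\ref{rmk:ass}. We do not know how to remove Zariski density for a general $\bH$. Our results concern ranks, and give no bound on Tate--Shafarevich groups.

\section{Local computations}
\subsection{A stratification}
Let $\bX=\bH\backslash\bG$, which is affine, and let $\bN$ be the unipotent radical of $\bB$.

\begin{definition}
A \emph{stratum} is a locally closed $\bB$-stable subvariety $\bC\subseteq\bX$, with invertible $\bB$-eigenfunctions $f_1,\dots,f_r$ such that each non-empty geometric fibre of $f=(f_i):\bC\to\mathbb G_m^r$ is a single $\bN$-orbit.
\end{definition}

Let $\bA_\bC\subseteq\bA$ be the common kernel of the weights of the $f_i$. It is the image in $\bA$ of the stabilizer in $\bB$ of any point of $\bC$.

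\begin{lemma}
Over $\bar F$, there is a finite filtration of $\bX$ by closed $\bB$-stable subsets whose successive differences are strata.
\end{lemma}
\begin{proof}
By noetherian induction, it suffices to find a non-empty open stratum in a non-empty closed $\bB$-stable subset $\bZ$. Let $\bZ'$ be an irreducible component. Since $\bZ'$ is affine and $\bN$ is unipotent, every element of $\bar F(\bZ')^\bN$ is a quotient of invariant regular functions. This field is therefore generated by finitely many non-zero regular $\bB$-eigenfunctions $f_i$.

Consider $f=(f_i)$ on the affine open set where all $f_i$ are invertible. By Rosenlicht's theorem, a general fibre contains a dense $\bN$-orbit. Unipotent orbits on affine varieties are closed, so a general fibre is a single orbit. The union of the fibres with this property is constructible, $\bB$-stable and dense in $\bZ'$. Its interior in $\bZ$ is the required stratum.
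\end{proof}

Fix such a filtration, and take $F_1$ large enough that it is defined over $F_1$ together with its functions. Let $n_0$ kill the component groups of all the $\bA_\bC$. For $\omega\in n_0X^*(\bA)$ there are two kinds of strata. Either $\omega$ is trivial on $\bA_\bC$, or we can choose $\theta_\bC\in X_*(\bA_\bC)$ with $\langle\omega,\theta_\bC\rangle\neq0$. We define $\Theta$ to be the multiset of these $\theta_\bC$.

If $\bX$ is spherical, we may take the $\bB$-orbits as strata, with $f$ the map from an orbit to $\bA_\bC\backslash\bA$.

\begin{example}\label{ex:FJ}
Embed $\GL_n\times\GL_n$ in $\GL_{2n}\times\mathbb G_m$ using $\nu=\det h_1/\det h_2$. Borel orbits correspond to Borel conjugacy classes of involutions in $\GL_{2n}$ of trace zero. Each class contains a monomial involution, which swaps some pairs of basis vectors and acts by signs on the others. Then $\bA_\bC$ is the graph of $\nu$ on the torus defined by $a_i=a_j$ for the swapped pairs $(i,j)$. On this torus $\nu=\prod a_i^{\pm1}$, where $i$ runs over the unpaired indices. Hence we can take $n_0=1$, and for $\omega$ the second projection we can take each $\theta_\bC$ of the form $(e_i,\pm1)$.
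\end{example}

\subsection{Jacquet modules}\label{ss:Jacquet}
Fix $\ell\in\mathscr L$, with norm $q$ and uniformizer $\varpi$. Italic letters denote $F_\ell$-points. Write $K_i=K_i(\ell)$, $A_i=A\cap K_i$ and $\Delta=K_0/K_1=A_0/A_1$. The order of $\Delta$ divides $q-1$. Let $\delta(a)=|\det(\mathrm{Ad}\,a\,|\,\mathrm{Lie}\,N)|$. For $a\in A$ which contracts $N\cap K_0$, put $U_a=[K_iaK_i]$.

We use Jacquet's lemma in the following integral form. For every smooth $\Or[G]$-module $\cS$, the map
\begin{equation}\label{eq:Jacquet}
\cS^{K_i}\to(\cS_N)^{A_i}
\end{equation}
is bijective and takes $U_a$ to $\delta(a)^{-1}a$. Indeed, for the pro-unipotent radical of $K_0$ the usual proof applies, because $q\in\Or^\times$ and the $U_a$ are invertible \cite{Vig}. One then takes $A_i$-invariants; compare \cite[\S3]{Tho}. It follows that $a\mapsto U_a$ extends to a homomorphism from $A$ to the units of the Hecke algebra, compatible with the trace from $K_1$ to $K_0$. We put $U_{\ell,\theta}=U_{\theta(\varpi)}$.

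Once $q^{1/2}$ is chosen, write $[a]=\delta(a)^{1/2}U_a$. Let $\Lambda=X_*(\bA)$, and let $W$ be the Weyl group. Then $\Or[\Lambda]$ acts through $\lambda\mapsto[\lambda(\varpi)]$. The subring $\Or[\Lambda]^W$ is central at level $K_0$. Under pullback from and trace to hyperspecial level, it matches the spherical Hecke algebra by the Satake isomorphism \cite[\S4.6]{HKP}. Viewing $\cE_\ell\in\Or[\Lambda]$ as a function on $\wh A$, we have
\begin{equation}\label{eq:Euler}
\cE_\ell(\chi)\equiv\prod_{\theta\in\Theta}(1-\theta(\chi))\pmod{q^{1/2}-1}.
\end{equation}

\subsection{Abstract norm relation}
Let $\cS=C_c^\infty(H\backslash G,\Or)$.

\begin{prop}\label{prop:local}
We have $\cE_\ell\cdot\cS^{K_0}\subseteq\Tr^{K_1}_{K_0}\cS^{K_1}$.
\end{prop}
\begin{proof}
For a locally closed $\bB$-stable $\bZ\subseteq\bX$, let $\cS(\bZ)$ be the space of locally constant, compactly supported $\Or$-valued functions on $Z\cap(H\backslash G)$. Put
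\[
J(\bZ)=\cS(\bZ)_N,\qquad D(\bZ)=J(\bZ)^{A_0}/\Tr J(\bZ)^{A_1}.
\]
Note that $q-1$ kills $D(\bZ)$. By \eqref{eq:Jacquet}, we must show that $\cE_\ell$ kills $D(\bX)$.

Let $\bZ'\subseteq\bZ$ be closed and $\bB$-stable. As $q$ is invertible, $0\to J(\bZ-\bZ')\to J(\bZ)\to J(\bZ')\to0$ is exact. Any $A_i$-invariant class is represented by an $A_i$-invariant function: average a representative over a large compact open subgroup of $N$ normalized by $A_0$. An invariant function on a closed subset extends to an invariant function. So the sequence stays exact on $A_i$-invariants, and
\[
D(\bZ-\bZ')\to D(\bZ)\to D(\bZ')
\]
is exact. It therefore suffices to treat a single stratum $\bC$.

Suppose that $\omega$ is trivial on $\bA_\bC$. Then some monomial $f_\omega$ in the $f_i^{\pm1}$ has weight $\omega$. Choose a subset $\Omega\subseteq F_\ell^\times$, stable under principal units, whose translates by $\Delta$ partition $F_\ell^\times$. Every $A_0$-invariant function $\Phi$ is the trace of the $A_1$-invariant function $\Phi\cdot(\mathbf 1_\Omega\circ f_\omega)$. Hence $D(\bC)=0$.

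Otherwise, let $a=\theta_\bC(\varpi)$. Through $f$, the module $J(\bC)$ is the space of compactly supported sections of a sheaf on $(F_\ell^\times)^r$. Its stalks are the $N$-coinvariants of functions on the fibres. A non-empty fibre is one $N$-orbit, since unipotent groups have trivial Galois cohomology. So each stalk is zero, or is identified with $\Or$ by an invariant measure. The element $a$ preserves every fibre and scales its measure by an integer power of $q$. Thus all stalks of $(1-U_a)\Phi$ are divisible by $q-1$, and a partition of unity gives $(1-U_a)\Phi=(q-1)\Phi'$ in $J(\bC)$. As $J(\bC)$ is torsion-free, $\Phi'$ is $A_0$-invariant if $\Phi$ is. Hence $1-U_a$ kills $D(\bC)$.
\end{proof}

\section{Construction of Euler systems}
\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:proofmain}
Let $K'\subseteq\bG(\mathbb A^S)$ be compact open, and let $Y(K')$ have level $K'$ away from $S$. A double coset $\bH(\mathbb A^S)gK'$ defines a finite map, induced by $h\mapsto hg$, from the Shimura variety of $\bH$ at the corresponding level to $Y(K')$. Pushing forward the invariant vector defines the motivic theta series
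\[
\mathcal Z:C_c^\infty(\bH(\mathbb A^S)\backslash\bG(\mathbb A^S),\Or)^{K'}\to\h^{2d}_{\mathrm{cont}}(Y(K'),\LL)
\]
of \cite[Proposition 2.7]{LS} and \cite[\S4.4]{CFL}. It commutes with translations, pullbacks and traces, hence with all Hecke operators. Indeed, on both sides the pullback to $K''\subseteq K'$ is the sum over the $K''$-orbits in a double coset, and the trace of such an orbit multiplies by the index of the stabilizers in $\bH(\mathbb A^S)$.

For $v\notin S$, let $\Phi_{0,v}$ be the indicator function of the hyperspecial orbit of the base point. For $\ell\in\mathscr L$, Proposition~\ref{prop:local} gives $\Phi_{1,\ell}$ of level $K_1(\ell)$ with trace $\cE_\ell\Phi_{0,\ell}$. The classes
\[
z_\m=\mathcal Z\Big(\bigotimes_{\ell\mid\m}\Phi_{1,\ell}\otimes\bigotimes_{v\nmid\m}\Phi_{0,v}\Big)
\]
have the required properties.\qed

\subsection{Local properties}
From now on $m=2d-1$.

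\begin{lemma}\label{lem:AJ}
Let $z$ be a geometrically trivial class in the image of $\mathcal Z$. Let $T$ be a torsion-free Galois quotient of $\h^m(Y(K')_{\bar E},\LL)$, and let $\wh T$ be the extension of $\Or$ by $T$ defined by $\AJ(z)$.
\begin{enumerate}
\item At $v\mid p$, the representation $\wh T\otimes L$ is de Rham. It is semistable over any extension of $E_v$ over which $T\otimes L$ is.
\item If $T$ is unramified at $v\nmid p$ with Frobenius weight $-1$, then $\wh T$ is unramified at $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
The extension is obtained by pullback and pushout from the geometric $\h^m$ of the complement of the support of $z$ \cite[Lemma 9.4]{Jan}. The local system $\LL\otimes L$ is de Rham \cite[Theorem 1.2]{LZ}, and the cohomology of a de Rham local system on a smooth variety is de Rham \cite[Theorem 1.1]{DLLZ}. So $\wh T\otimes L$ is potentially semistable. Over a field where $T\otimes L$ is semistable, inertia acts on $D_{\mathrm{pst}}(\wh T\otimes L)$ unipotently and through a finite group, hence trivially. Part (2) holds because $\Hom(\Z_p(1),T)$ has no Frobenius invariants.
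\end{proof}

\section{Descent}
For $v\mid p$, let $\h^1_g(F_v,-)$ denote the de Rham classes. At all other places put $\h^1_g=\h^1$. By \cite[\S3]{BK}, we have $\h^1_g=\h^1_f$ for pure representations of weight $-1$ or $0$, and the spaces $\h^1_f$ of Tate dual representations are orthogonal. In particular, Lemma~\ref{lem:AJ} shows that $c\in\h^1_f(E,V)$.

Fix a Galois extension $F_\infty\supseteq F(\mu_{p^\infty})$ of $F$ cut out by a semisimple $p$-adic representation of $\Gal_{F,S}$, and an element $\sigma\in\Gal(F_\infty/F(\mu_{p^\infty}))$. In the applications, $F_\infty$ is the Galois closure over $F$ of the extension of $F_1$ cut out by $\rho$, $V$ and $\varepsilon$.

\subsection{Patched cohomology}
Fix a non-principal ultrafilter on the positive integers $j$. Limits and the words ``almost all $j$'' refer to it. Let $\Gamma$ be the ultrapower of $\Gal_F$. Taking limits gives a homomorphism $\Gamma\to\Gal_F$.

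An \emph{ultraprime} $\bl$ is a sequence of places $\ell_j\notin S$, with chosen decomposition groups and Frobenius lifts $\varphi_j$, such that $\varphi_j\to\sigma$ in $\Gal(F_\infty/F)$. The norms $q_j$ then tend to $1$ in $\Z_p$, so almost all $\ell_j$ avoid any given finite set. Let $\tau_j$ be an element of inertia generating its maximal pro-$p$ quotient, and put $\varphi=(\varphi_j)$ and $\tau=(\tau_j)$ in $\Gamma$.

Let $\Sigma$ consist of $S$ and finitely many ultraprimes, and let $\Sigma_j$ be its $j$-th term. A \emph{patched lattice} is a finite free $\Or$-module $T$ with continuous actions of $\Gal_{F,\Sigma_j}$ on $T/p^{n_j}$ for almost all $j$, where $n_j\to\infty$. We are free to lower the $n_j$. In the limit, $\Gamma$ acts on the \emph{patched representation} $M=T\otimes L$. Put
\[
\h^i(\Sigma,M)=L\otimes_\Or\varprojlim_n\ \lim_j\ \h^i(\Gal_{F,\Sigma_j},T/p^n),
\]
where the inner limit is the ultraproduct. Define $\h^i(F_v,M)$ for $v\in\Sigma$ in the same way.

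We only use iterated extensions of ordinary representations of $\Gal(F_\infty/F)$. For fixed $n$, the groups above then have order bounded in $j$. Ultraproducts and inverse limits of finite groups are exact. Hence long exact sequences, Shapiro's lemma, local duality and the Poitou--Tate sequence pass to the limit, cf.~\cite{Swe}. Archimedean terms vanish after tensoring with $L$. We use the following facts.
\begin{enumerate}
\item[(P1)] A class in $\h^1(\Sigma,M)$ is represented by a patched extension, hence by a cocycle on $\Gamma$. If this cocycle takes values in a subrepresentation, then it defines a class there, since the same holds modulo each $p^n$ for almost all $j$.
\item[(P2)] For $v\in S$, the group $\Gal_{F_v}$ has only finitely many continuous actions on $T/p^n$. So $M$ is an ordinary representation of $\Gal_{F_v}$, with its usual cohomology.
\item[(P3)] If $\sigma$ has no eigenvalue $1$ on the constituents of $M$, then $\h^*(F_\bl,M)=0$ for every ultraprime $\bl$.
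\item[(P4)] If $\gamma\in\Gamma$ has limit $\sigma$, there is an ultraprime outside $\Sigma$ whose Frobenius $\varphi$ acts on $M$ as $\gamma$. This is Chebotarev's theorem, applied for each $j$.
\item[(P5)] Let $v\mid p$. Suppose that each $T/p^{n_j}$ is a subquotient of a lattice in a representation which is semistable over a fixed extension of $F_v$, with Hodge--Tate weights in a fixed interval. Then $M$ is de Rham at $v$. This follows from (P2) and Liu's theorem \cite{Liu07}, which says that a lattice whose reductions are all subquotients of semistable lattices with bounded weights is semistable.
\end{enumerate}

\begin{lemma}\label{lem:recip}
Let $\bl\notin\Sigma$. Suppose that $\kappa\in\h^1(\Sigma\cup\{\bl\},M)$ and $y\in\h^1(\Sigma,M^*(1))$ are orthogonal at every $v\in\Sigma$. Then $\kappa(\tau)$ is fixed by $\varphi$, and $\langle\kappa(\tau),y(\varphi)\rangle=0$.
\end{lemma}
\begin{proof}
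The first claim follows from the tame relation $\varphi_j\tau_j\varphi_j^{-1}=\tau_j^{q_j}$. As $y$ is unramified at $\bl$, the local pairing there is $\langle\kappa(\tau),y(\varphi)\rangle$ up to a unit. The local pairings sum to zero.
\end{proof}

\subsection{Lifting dual classes}
A \emph{dual Selmer class} for $M$ is a class in $\h^1(\Sigma,M^*(1))$ orthogonal to $\h^1_g(F_v,M)$ for all $v\in\Sigma$.

Let $0\to M'\to M\to M''\to0$ be an exact sequence of patched representations, de Rham above $p$, with $M''$ ordinary. Define $\cF_v\subseteq\h^1(F_v,M)$ to be $\h^1_g$ for $v\in S$. At an ultraprime, let $\cF_v$ consist of the classes with unramified image in $\h^1(F_v,M'')$.

\begin{lemma}\label{lem:lift}
Suppose that $\h^1_g(\Gal_{F,S},M'')=0$. Then every dual Selmer class $y$ for $M'$ lifts to a class $\hat y\in\h^1(\Sigma,M^*(1))$ orthogonal to all $\cF_v$.
\end{lemma}
\begin{proof}
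The preimage of $\cF_v$ in $\h^1(F_v,M')$ is $\h^1_g(F_v,M')$. For $v\mid p$, this holds because the sequence splits after tensoring with $B_{\mathrm{dR}}$. Let $\cF_v''$ be the image of $\cF_v$ in $\h^1(F_v,M'')$. A class in $\h^1(\Sigma,M'')$ which lies in every $\cF_v''$ comes from $\h^1_g(\Gal_{F,S},M'')$, so it is zero.

The obstruction to lifting $y$ is $\partial y\in\h^2(\Sigma,M''^*(1))$. Its pairing with $a\in\h^0(F_v,M'')$ is $\pm\langle\partial a,y\rangle_v$, which vanishes since $\partial a$ maps to $0\in\cF_v$. So $\partial y$ is locally trivial. By Poitou--Tate duality and the previous paragraph, it is zero.

Choose a lift $\hat y$. The functional $\langle-,\hat y\rangle_v$ on $\cF_v$ factors through $\cF_v''$, because $y$ is a dual Selmer class. By Poitou--Tate duality again, $\h^1(\Sigma,M''^*(1))\to\bigoplus_v(\cF_v'')^*$ is surjective. We can therefore correct $\hat y$ so that all these functionals vanish.
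\end{proof}

\subsection{The commutator identity}
Let $M$ be a patched representation, de Rham above $p$, such that $\sigma$ has no eigenvalue $1$ on its constituents. Let $\fg\subseteq\End M$ be an ordinary subrepresentation. Let $x\in\h^1(\Sigma,M)$ be de Rham above $p$. A cocycle $D$ with values in $\End M$ defines a self-extension $M_D=M\otimes L[\epsilon]/(\epsilon^2)$, on which $g$ acts as $(1+\epsilon D(g))g$.

\begin{definition}
We say that $x$ \emph{deforms in the direction} $e\in\fg$ if the following holds for every ultraprime $\bl\notin\Sigma$. There is a patched cocycle $D$ with values in $\fg$, unramified outside $S\cup\{\bl\}$, such that $D(\tau)\in L^\times e$ and $x$ lifts to a class in $\h^1(\Sigma\cup\{\bl\},M_D)$ whose extension is de Rham above $p$.
\end{definition}

Let $\Gamma_0\subseteq\Gamma$ be the group of elements which act trivially on $M$ and have trivial limit in $\Gal(F_\infty/F)$.

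\begin{theorem}\label{thm:descent}
Suppose that $\h^1_g(\Gal_{F,S},\fg)=0$ and that $x$ deforms in the direction $e$. Then every dual Selmer class $y$ for $M$ satisfies
\[
\langle e\,x(g),y(h)\rangle=\langle e\,x(h),y(g)\rangle\qquad\text{for all }g,h\in\Gamma_0.
\]
\end{theorem}
\begin{proof}
Let $\wh M$ be the extension of $L$ by $M$ defined by $x$. Let $\fh\subseteq\Hom(\wh M,M)$ consist of the maps whose restriction to $M$ lies in $\fg$. There is an exact sequence
\[
0\to M\to\fh\to\fg\to0.
\]
Lift $y$ to $\hat y\in\h^1(\Sigma,\fh^*(1))$ by Lemma~\ref{lem:lift}. Lift $\sigma$ to $\Gal_F\subseteq\Gamma$. The element $e$ is fixed by $\sigma$, by the tame relation. Since $\sigma-1$ is invertible on $M$, it has a unique $\sigma$-invariant lift $\hat e\in\fh$.

Let $\gamma\in\Gamma_0$ act trivially on $\wh M$. By (P4), choose $\bl\notin\Sigma$ whose Frobenius acts as $\gamma\sigma$ on the extension defined by $\hat y$. A lift of $x$ to $M_D$ is an extension of $\wh M$ by $M$ whose cocycle $\kappa$ restricts to $D$ on $M$. So $\kappa$ defines a class in $\h^1(\Sigma\cup\{\bl\},\fh)$, and it lies in $\cF_v$ for all $v\in\Sigma$. By Lemma~\ref{lem:recip}, $\kappa(\tau)$ is a non-zero multiple of $\hat e$, and $\langle\hat e,\hat y(\gamma\sigma)\rangle=0$. Comparing with the case $\gamma=1$ gives
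\[
\langle\hat e,\hat y(\gamma)\rangle=0.
\]

Now take $\gamma=ghg^{-1}h^{-1}$. It acts trivially on $\wh M$, because $x$ is a homomorphism on $\Gamma_0$. The cocycle relation gives $\hat y(\gamma)=(g-1)\hat y(h)-(h-1)\hat y(g)$. Moreover $(g^{-1}-1)\hat e=e\,x(g)\in M\subseteq\fh$. Therefore
\[
0=\langle\hat e,\hat y(\gamma)\rangle=\langle e\,x(g),y(h)\rangle-\langle e\,x(h),y(g)\rangle.\qedhere
\]
\end{proof}

Let $U$ be a semisimple representation of $\Gal(F_\infty/F)$ which is pure of non-zero weight. The Lie algebra of this group is reductive, and it acts semisimply on $U$ without invariants. So its first cohomology vanishes, and $\h^1(F_\infty/F,U)=0$ by Lazard's comparison theorem. Thus
\begin{equation}\label{eq:res}
\h^1(F,U)\to\Hom(\Gal_{F_\infty},U)\quad\text{is injective.}
\end{equation}

\begin{lemma}\label{lem:linear}
Let $U,U'$ be irreducible representations of $\Gal(F_\infty/F)$, pure of weight $-1$, and let $b:U\times U'\to L$ be a non-zero bilinear form. Let $0\neq x\in\h^1(F,U)$ and $y\in\h^1(F,U')$. Suppose that, for a fixed sign, $b(x(g),y(h))=\pm b(x(h),y(g))$ for all $g,h\in\Gal_{F_\infty}$. Then $y$ is the image of $x$ under an element of $\Hom_{\Gal_F}(U,U')$.
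\end{lemma}
\begin{proof}
The span of the vectors $(x(g),y(g))$ is a subrepresentation of $U\oplus U'$. It surjects onto $U$ by \eqref{eq:res}. If it contains $(0,u')$, then the identity gives $b(U,u')=0$. So it does not contain $U'$, and hence meets $U'$ trivially. It is therefore the graph of an equivariant map, and we conclude by \eqref{eq:res}.
\end{proof}

\section{Anticyclotomic deformations}
In this section we assume the hypotheses of Theorem~\ref{thm:char}. Let $T\subseteq V$ be the image of the integral cohomology, and let $\eta$ be the quadratic character of $E/F$.

\subsection{Classes over anticyclotomic fields}
Work with $\bG\times\U(1)$. Give $\U(1)$ a neat level at $S$, the level $\{u:u^{n_0}\equiv1\bmod\ell\}$ at $\ell\mid\m$, and the maximal level elsewhere. Its Shimura variety is the spectrum of an anticyclotomic extension $E[\m]$ of $E$. Put $\mathcal G_\m=\Gal(E[\m]/E)$. The extension $E[\m]/E[1]$ is unramified outside $\m$, and $\Gal(E[\ell]/E[1])=\Delta$ is the inertia group at either place above $\ell$.

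The operator $\prod_{w\in W}w(\cE_\ell)$ is spherical and divisible by $\cE_\ell$. By Proposition~\ref{prop:local}, it takes $\Phi_{0,\ell}$ to a trace from level $K_1(\ell)$. Take a further trace to hyperspecial level in the factor $\bG$, which multiplies the relation by the index of the Iwahori subgroup. The construction of \S\ref{ss:proofmain}, followed by $t_0$ and the Abel--Jacobi map, now gives classes
\[
c_\m\in\h^1(E,T\otimes\Or[\mathcal G_\m]).
\]
The augmentation of $c_1$ is a non-zero multiple of $c$. The class $c_{\m\ell}$ maps to $P_\ell(\mathrm{Frob}^{\pm1})c_\m$, where $\mathrm{Frob}$ is a Frobenius element above $\ell$ and $P_\ell\in\Or[X^{\pm1}]$. By \eqref{eq:Euler} and hypothesis (2), along any ultraprime we have
\begin{equation}\label{eq:nonzero}
\lim_jP_{\ell_j}(1)=|W|\prod_{w\in W}\prod_{\theta\in\Theta}(1-\theta(w\chi,1))\neq0.
\end{equation}

Let $a=[E[1]:E]$. Given an ultraprime, choose surjections $\log:\Gal(E[\ell_j]/E[1])\to\Z/p^{n_j}$ with $\log\tau_j=1$ and $n_j\to\infty$. The formula $\psi(g)=\log(g^a)$ defines a patched homomorphism on $\Gal_E$, with $\psi(\tau)=a$. It is anticyclotomic. So it extends to a cocycle of $\Gal_F$ with values in $L(\eta)$ which vanishes on a fixed complex conjugation.

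Let $\bl_1,\bl_2$ be distinct ultraprimes, with characters $\psi_1,\psi_2$. Let $R_i=L[\epsilon_i]/(\epsilon_i^2)$, where $\Gal_E$ acts by $1+\epsilon_i\psi_i$ and complex conjugation acts by $\epsilon_i\mapsto-\epsilon_i$. The classes $c_{\ell_{1,j}}$ and $c_{\ell_{1,j}\ell_{2,j}}$ specialize to patched classes over $E$ with coefficients in $V\otimes R_1$ and $V\otimes R_1\otimes R_2$. By Lemma~\ref{lem:AJ} and (P5), their extensions are de Rham above $p$, and unramified outside $S$ and the ultraprimes involved. By \eqref{eq:nonzero}, we can multiply them by units so that the first lifts $c$ and the second lifts the first.

Put $M=\Ind_E^FV$. Let $e\in\End M$ act by $1$ on $V$ and by $-1$ on its conjugate. Then $\fg=Le\simeq L(\eta)$, and $\h^1_g(\Gal_{F,S},\fg)=0$ by the finiteness of the class number. The induction of $V\otimes R_1$ is the self-extension of $M$ with cocycle $\psi_1e$. The same applies with $V\otimes R_1$ in place of $V$ and $\psi_2$ in place of $\psi_1$. Using Shapiro's lemma, we have proved the following.

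\begin{prop}\label{prop:anti}
The class $c\in\h^1(F,M)$ deforms in the direction $e$. For any ultraprime $\bl_1$, it has a lift $\tilde c\in\h^1(S\cup\{\bl_1\},M\otimes R_1)$ which deforms in the direction $e\otimes1$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:char}}
We must show that $\h^1_f(F,M)=Lc$. If $M$ is absolutely irreducible, this follows from Proposition~\ref{prop:anti}, Theorem~\ref{thm:descent} and Lemma~\ref{lem:linear}, since $M\simeq M^*(1)$.

Otherwise $M=U\oplus U\eta$, where $U$ extends $V$ to $\Gal_F$. The two summands are not isomorphic, and $e$ exchanges them. We may assume that the component $c^+$ of $c$ in $U$ is non-zero.

First let $y\in\h^1_f(F,(U\eta)^*(1))$. By Theorem~\ref{thm:descent}, $\langle ec^+(g),y(h)\rangle$ is symmetric in $g,h\in\Gal_{F_\infty}$. As $(U\eta)^*(1)\simeq U\eta\not\simeq U$, Lemma~\ref{lem:linear} gives $y=0$. Hence $\h^1_f(F,U\eta)=0$ and $c=c^+$.

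Now let $y\in\h^1_f(F,U^*(1))$. Choose $\bl_1$, and put $\Sigma=S\cup\{\bl_1\}$. Multiplication by $\epsilon_1e$ gives an exact sequence
\[
0\to U\to U\eta\otimes R_1\to U\eta\to0.
\]
By the vanishing just proved, Lemma~\ref{lem:lift} and (P3), $y$ lifts to a dual Selmer class $\tilde y$ for $U\eta\otimes R_1$. This is a direct summand of $M\otimes R_1$. Applying Theorem~\ref{thm:descent} to $M\otimes R_1$, we obtain
\[
\langle e\tilde c(g),\tilde y(h)\rangle=\langle e\tilde c(h),\tilde y(g)\rangle\qquad(g,h\in\Gamma_0).
\]
The inertia element $\tau$ at $\bl_1$ acts on $M\otimes R_1$ by $1+a\epsilon_1$. Replacing $g$ by $\tau g\tau^{-1}$ gives
\[
\langle(1+a\epsilon_1)e\tilde c(g),\tilde y(h)\rangle=\langle(1-a\epsilon_1)e\tilde c(h),\tilde y(g)\rangle.
\]
Subtracting, we find $\langle c(g),y(h)\rangle=-\langle c(h),y(g)\rangle$ on $\Gamma_0$. For $g\in\Gal_{F_\infty}$, the element $g^a\tau^{-\psi_1(g)}$ lies in $\Gamma_0$. Since $c$ and $y$ are unramified at $\bl_1$, the identity holds on $\Gal_{F_\infty}$. By Lemma~\ref{lem:linear}, $\h^1_f(F,U^*(1))$ has dimension at most one. As $U\simeq U^*(1)$, the theorem follows.\qed

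\subsection{Proof of Corollary~\ref{cor:FJ}}
Take the Shimura varieties over $EE_1$ and regard them as $E$-schemes. The middle cohomology is then induced from $\Gal_{EE_1}$, and has $V$ as a quotient. The class $c$ is a non-zero multiple of the component in the statement. The representation $V$ is pure by \cite{Car1,Car2}, and we take $\rho=V\otimes\varepsilon^{-1/2}$. Hypothesis (1) holds because $V_\pi\simeq V_\pi^*(1)$. Over $\bar F$ we are in the situation of Example~\ref{ex:FJ}. So hypothesis (2) only asks for an element of $\Gal_{F_1(\mu_{p^\infty})}$ with no eigenvalue $1$ on $V$.

Let $\mathfrak l\supseteq\mathfrak l^0$ be the $L$-spans in $\End V$ of the Lie algebras of the images of $\Gal_F$ and $\Gal_{F_1(\mu_{p^\infty})}$. As $(\det V)^2=\varepsilon^{2n}$, the space $\mathfrak l^0$ is the kernel of the trace on $\mathfrak l$, and it has codimension one. A $\Gal_F$-stable complement is a trivial representation, so it consists of scalars by Schur's lemma. Thus $1\in\mathfrak l$.

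By Sen's theorem, $\mathfrak l\otimes_L\mathbb C_p$ contains the Hodge--Tate operator. Its eigenvalues are integers, and its trace is $n$ if $\varepsilon$ is given weight $1$. Subtracting $\frac12$ gives an invertible element of $\mathfrak l^0\otimes_L\mathbb C_p$. So the determinant does not vanish identically on the Lie algebra of the image of $\Gal_{F_1(\mu_{p^\infty})}$. The exponential of a small invertible element of this Lie algebra has no eigenvalue $1$.\qed

\section{Deformations from diamond operators}
We now prove Theorem~\ref{thm:nochar}. Let $\omega$ be $n_0$ times the sum of the positive roots, and put $Y_0(\ell)=Y_{1,0}(1,\ell)$. Cohomology of varieties in this section is geometric.

\subsection{Assumptions}
Let $\TT^\ell$ be the Hecke algebra away from $S$ and $\ell$. The Artin map $\mathrm{Art}$ sends uniformizers to arithmetic Frobenius elements. Let $r$ be the representation of $\wh G$ attached to the Shimura cocharacter, or its dual, according to one's sign conventions. We only use that $r$ is non-trivial, irreducible and minuscule. The letter $\mu$ runs over its weights.

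\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}
\item The generalized $\phi$-eigenspace of $\h^*(Y,\LL)\otimes L$ is an eigenspace $\VV$ in degree $m$. Moreover $\VV\simeq V\otimes L^k$ for some $k$, and $V|_{\Gal_{F_1}}\simeq(r\circ\rho)\otimes\varepsilon^{1/2}$.
\end{enumerate}
For all but finitely many $\ell\in\mathscr L$ there is $t_\ell\in\TT^\ell$, with $\phi(t_\ell)$ of bounded valuation, such that the following hold.
\begin{enumerate}
\item[(2)] For $Y'=Y_0(\ell)$ and $Y'=Y_1(\ell)$, the operator $t_\ell$ kills $\h^i(Y',\LL)$ for $i\neq m$, and the torsion of $\h^m(Y',\LL)$.
\item[(3)] The representation $t_\ell\h^m(Y_1(\ell),\LL)\otimes L$ is unramified of weight $-1$ outside $S\cup\{\ell\}$. Above $p$, it is semistable over an extension independent of $\ell$, with Hodge--Tate weights bounded independently of $\ell$.
\item[(4)] On this representation, for all $v\in\mathscr L$ and all $w$ in the Weil group of $F_v$,
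\[
\prod_\mu\Big(w-\varepsilon^{1/2}(w)\big[\mu(\mathrm{Art}^{-1}w)\big]\Big)=0.
\]
For $v\neq\ell$, the coefficients of this polynomial are read as spherical Hecke operators.
\end{enumerate}
\end{assumption}

\begin{remark}\label{rmk:ass}
For compact $Y$, conditions (1), (3) and (4) are predicted by Kottwitz's conjecture and local--global compatibility. Condition (4) is then the Cayley--Hamilton theorem. Condition (2) holds whenever the mod $p$ cohomology localized at $\phi$ is concentrated in degree $m$. Results of this kind are proved in \cite{CS,Peng,YZ}. The simplest case is a product of compact Shimura curves with constant coefficients. There the cohomology is torsion-free, the operator $T_v^2-(q_v+1)^2$ kills $\h^0$ and $\h^2$ of each curve, and the compatibilities are due to Carayol and Saito.
\end{remark}

Choose regular cocharacters $\lambda_i$ which generate $\Lambda$. As $\wh G$ is semisimple, $\rho(\Gal_{F_1(\mu_{p^\infty})})$ is Zariski dense. We can therefore choose $\sigma$ in this group such that $\rho(\sigma)$ is conjugate to a regular element $\chi\in\wh A(\Or)$ on which none of the characters
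\[
\theta\in\Theta,\qquad\mu,\qquad\mu-\mu'\ \ (\mu\neq\mu'),\qquad\lambda_i-w\lambda_i\ \ (1\neq w\in W)
\]
takes the value $1$. Let $\fg\subseteq\End V$ be the image of $\mathrm{Lie}\,\wh G$. It is stable under $\Gal_F$ and pure of weight $0$. Let $e\in\fg$ act by $\langle\omega,\mu\rangle$ on the $\mu(\chi)$-eigenspace of $\sigma$. By the choice of $\omega$, it generates $\fg$ as a Galois module.

By (1), we can choose $t_0$ so that it kills $\h^i(Y,\LL)$ for all $i\neq m$, and $T=t_0\h^m(Y,\LL)$ is a lattice in $\VV$. Put $x=t_0\AJ(t_0z_1)\in\h^1(F,T)$. A projection $\VV\to V$ sends $x$ to $c$.

\subsection{Construction of the deformation}
Fix an ultraprime $\bl$. Enlarging $L$ once, we may represent the Satake parameters at all $\ell_j$ by elements $\chi_j\in\wh A(\Or)$, and we may arrange that $\chi_j\to\chi$. Choose $n_j\to\infty$ with $q_j^{1/2}\equiv1\pmod{p^{n_j}}$. Let $\log:\F_{\ell_j}^\times\to\Z/p^{n_j}$ send $\mathrm{Art}^{-1}\tau_j$ to $1$.

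\begin{prop}\label{prop:deform}
There is a patched self-extension $\VV_D$ of $\VV$, unramified outside $S\cup\{\bl\}$, with a commuting action of $\prod_j\TT^{\ell_j}[\bA(F_{\ell_j})]$, such that the following hold.
\begin{enumerate}
\item[(a)] This ring acts on the submodule $\VV$ and on the quotient $\VV$ by the character $\lim_j(\phi,\chi_j)$.
\item[(b)] For some $C\neq0$, each sequence $a$ of integral points of $\bA$ acts by $1+\epsilon\,C\log\omega(a)$.
\item[(c)] The limit of any sequence of relations from Assumption~\ref{ass}(4) holds on $\VV_D$.
\item[(d)] The class $x$ lifts to $\h^1(S\cup\{\bl\},\VV_D)$, and the resulting extension is de Rham above $p$.
\end{enumerate}
\end{prop}
\begin{proof}
We work with one $j$, and write $\ell=\ell_j$, $n=n_j$, $t=t_\ell$ and $R=\Or/p^n$. We may assume that $t_0\in\TT^\ell$. Put
\[
M=\h^m(Y_1(\ell),\LL),\qquad\bar M=\h^m(Y_0(\ell),\LL/p^n),
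\]
and let $\tr:M\to\bar M$ be the trace. Let $A$ act on $T$ through $\chi_j$. ``Equivariant'' refers to $\TT^\ell$, $A$ and $\Gal_F$.

\emph{Step 1: the Bockstein map.} A finitely generated $\Or[\Delta]$-module $Q$ defines a sheaf on $Y_0(\ell)$ through the cover $Y_1(\ell)$. Write $\h^i(Q)$ for the cohomology of its tensor product with $\LL$. Then $M=\h^m(\Or[\Delta])$ and $\bar M=\h^m(R)$. The correspondences defining $\TT^\ell$ and the $U_a$ lift $\Delta$-equivariantly to the cover, so they act functorially in $Q$.

Write $Q$ as a quotient of a free module. Descending induction and (2) show that $t^{2m+1-i}$ kills $\h^i(Q)$ for $m<i\leq2m+1$. In particular $t^m\bar M\subseteq\tr(M)$. Also, $t^2$ kills $\h^{m-1}(R)$ by (2).

Let $\Delta$ act on $R[\epsilon]$ by $1+\epsilon\log\omega$, and put $M_0=\ker(\tr)$. The map $\Or[\Delta]\to R[\epsilon]$ and the sequence $0\to R\to R[\epsilon]\to R\to0$ give an equivariant map
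\[
b:M_0\to\bar M/\partial\h^{m-1}(R),\qquad b((a-1)u)=\log\omega(a)\,\tr(u)\quad(a\in\Delta,\ u\in M).
\]

\emph{Step 2: change of level.} Put
\[
s=\prod_i\prod_{w\neq1}\big(\lambda_i-\lambda_i(w\chi_j)\big)\in\Or[\Lambda].
\]
It vanishes at $w\chi_j$ for $w\neq1$, and $s(\chi_j)$ has a non-zero limit. The polynomial $\prod_w(X-w\lambda_i)$ has $W$-invariant coefficients and has $\lambda_i$ as a root. Hence $(\lambda_i-\lambda_i(\chi_j))s$ lies in the ideal generated by the elements $f-f(\chi_j)$ with $f\in\Or[\Lambda]^W$. It follows that the maps
\[
\alpha=\phi(t)^{m+1}\cE_\ell(\chi_j)\,s\circ\pr^*:T\to\bar M,\qquad\beta=|W|\phi(t)^4\,t_0^2\circ\pr_*\circ s:\bar M\to T/p^n
\]
are equivariant. In $\beta$, the first $t_0$ maps $\h^m(Y,\LL/p^n)$ into $\h^m(Y,\LL)/p^n$, and the second maps this to $T/p^n$.

Since $q^{1/2}=1$ in $R$, the Iwahori--Hecke algebra over $R$ is $R[\Lambda\rtimes W]$. We have $\pr^*\pr_*=\sum_ww$, $w\circ\pr^*=\pr^*$ and $\pr_*\pr^*=|W|$. Thus $|W|\,\pr_*f\,\pr^*=|W|\sum_ww(f)$ for all $f\in\Or[\Lambda]$. Taking $f=s^2$ shows that $\beta\alpha$ is multiplication by
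\[
C_j=|W|\,\phi(t)^{m+5}\phi(t_0)^2\,\cE_\ell(\chi_j)\,s(\chi_j)^2.
\]
By \eqref{eq:Euler} and the choice of $\sigma$, the limit $C$ of the $C_j$ is non-zero.

\emph{Step 3: the extension.} One factor $\phi(t)^2$ in $\beta$ ensures that $\beta b:M_0\to T/p^n$ is defined. The other ensures that it kills $M_0[t^2]$. Let
\[
P=\{(u,v)\in M\oplus T:\tr(u)=\alpha(v)\}.
\]
As $\alpha(T)\subseteq t^m\bar M$, this is an extension of $T$ by $M_0$. Push it out along $\beta b$ and reduce modulo $p^n$. Since $T$ is free, we obtain an equivariant exact sequence
\[
0\to T/p^n\to\wt T\to T/p^n\to0.
\]
By Steps 1 and 2, $a\in\Delta$ acts on $\wt T$ by $1+\epsilon\,C_j\log\omega(a)$. The map $(u,v)\mapsto(t^2u,v)$ embeds $P/M_0[t^2]$ in $t^2M\oplus T$. By (2), $t^2M$ is a quotient of the lattice $M'=tM/\mathrm{torsion}$. So $\wt T$ is an equivariant subquotient of $M'\oplus T\oplus T$. The relations (4) hold on $M'$, and they hold on $T$ by (1). They therefore hold on $\wt T$.

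\emph{Step 4: the class.} The class $t\,t_0^2\,s\,z_\ell$ is geometrically trivial. Let $\xi_0$ be a cocycle with values in $M$ representing its Abel--Jacobi class. By Theorem~\ref{thm:main},
\[
\tr(\xi_0)=\phi(t)\,\cE_\ell(\chi_j)\,s\,\pr^*x+\partial\bar u
\]
for some $\bar u\in\bar M$, where $\partial\bar u$ is its coboundary. Choose $u\in M$ with $\tr(u)=t^m\bar u$, and put $\xi=t^m\xi_0-\partial u$. Then $(\xi,x)$ is a cocycle with values in $P$. Its image in $\wt T$ lifts $x$.

As in Step 3, the extension of $R$ by $\wt T$ defined by this lift is a subquotient of $\wh M'\oplus\wh T\oplus T$. Here $\wh M'$ and $\wh T$ are the extensions defined by $t\xi$ and $x$. By Lemma~\ref{lem:AJ} and (3), these lattices are unramified outside $S\cup\{\ell\}$, and they are semistable above $p$ over a fixed field with bounded weights. Passing to the limit in $j$ and using (P5) completes the proof.
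\end{proof}

\subsection{Identification of the deformation}
Put $\fg_k=\fg\otimes\End(L^k)\subseteq\End\VV$.

\begin{prop}\label{prop:identify}
We have $D(\tau)=Ce\otimes1$, and $D$ is cohomologous to a cocycle with values in $\fg_k$.
\end{prop}
\begin{proof}
By (a) and Schur's lemma, Hecke operators act on $\VV_D$ through the commutative ring $\mathcal C=L\oplus\epsilon\End(L^k)$. Let $\wh G^\circ\subseteq\wh G$ be the dense open set of semisimple elements which have trivial stabilizer in $W$ and distinct eigenvalues under $r$. Let $\Gamma_1\subseteq\Gamma$ be the ultrapower of $\Gal_{F_1}$.

Let $g\in\Gamma_1$ have $\rho(g)\in\wh G^\circ$, conjugate to $\chi_g\in\wh A$. Suppose that
\begin{equation}\label{eq:CH}
\prod_\mu\big(g-\varepsilon^{1/2}(g)\mu(\chi_g)(1+\epsilon b_\mu)\big)=0\quad\text{on }\VV_D,\qquad b_\mu\in\End(L^k).
\end{equation}
Then the diagonal blocks of $D(g)$, with respect to the eigenspaces of $g$ on $\VV$, are the $b_\mu$. To see this, remove the other blocks by conjugating by an element of $1+\epsilon\End\VV$, which commutes with $\mathcal C$. On each block, all factors of \eqref{eq:CH} but one are then invertible.

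By (c) with $v=\ell_j$, a relation \eqref{eq:CH} holds for $g=\varphi$ and for $g=\tau\varphi$. By (b), the two values of $b_\mu$ differ by $C\langle\omega,\mu\rangle$. So these are the diagonal blocks of $D(\tau)=D(\tau\varphi)-D(\varphi)$. The other blocks vanish, because $D(\tau)$ commutes with $\varphi$. This proves the first claim.

For a general $g$ as above, choose places $v_j\in\mathscr L$, different from $\ell_j$, whose Frobenius elements act as $g$ on $\VV_D$ and have the same limit as $g$ in $\Gal(F_\infty/F)$. The Hecke algebras at the $v_j$ give a homomorphism $L[\Lambda]^W\to\mathcal C$ lifting evaluation at $\chi_g$. Since $\wh A\to\wh A/W$ is \'etale at $\chi_g$, it is evaluation at $\chi_g(1+\epsilon\zeta)$ for some $\zeta\in\mathrm{Lie}\,\wh A\otimes\End(L^k)$. By (c), relation \eqref{eq:CH} holds with $b_\mu=\mu(\zeta)$. So the diagonal part of $D(g)$ lies in $\fg_k$. Writing $\bar D$ for the image of $D$ in $Q=(\End\VV)/\fg_k$, we conclude that
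\[
\bar D(g)\in(\rho(g)-1)Q.
\]

Consider the Zariski closure of $(\bar D,\rho)(\Gamma_1)$ in $Q\rtimes\wh G$. It surjects onto $\wh G$. Since $\wh G$ is reductive, after changing $\bar D$ by a coboundary it equals $Q'\rtimes\wh G$ for a subrepresentation $Q'\subseteq Q$. The condition $u\in(g-1)Q$ is unaffected by coboundaries. It is closed in $Q\times\wh G^\circ$, where $g-1$ has constant rank. Hence $Q'\subseteq(g-1)Q$ for all $g\in\wh G^\circ$, so $Q'$ has no zero weight. But the weights of $\End V$ lie in the root lattice, and every non-zero representation with such weights has a zero weight. Thus $Q'=0$, and $\bar D$ is a coboundary on $\Gamma_1$. As $\Gamma_1$ has finite index in $\Gamma$, it is a coboundary on $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:adjoint}
We have $\h^1_f(F,\fg)=0$.
\end{lemma}
\begin{proof}
Let $y\in\h^1_f(F,\fg^*(1))$ and $\gamma\in\Gal_{F_\infty}$. By (P4), choose $\bl$ with $y(\varphi)=y(\gamma\sigma)$. Applying the trace of $\End(L^k)$ to $D$ gives a class with values in $\fg$, de Rham above $p$, whose value at $\tau$ is $kCe$. By Lemma~\ref{lem:recip}, $\langle e,y(\gamma\sigma)\rangle=0$. Comparing with $\gamma=1$, we see that $y(\Gal_{F_\infty})$ is orthogonal to $e$. It is Galois-stable and $e$ generates $\fg$, so $y=0$ by \eqref{eq:res}.

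Neither $\fg$ nor $\fg^*(1)$ has global invariants. The Greenberg--Wiles formula therefore gives
\[
\dim\h^1_f(F,\fg)=\sum_{v\mid p}\dim_L\big(D_{\mathrm{dR},v}(\fg)/\mathrm{Fil}^0\big)-\sum_{v\mid\infty}\dim\h^0(F_v,\fg).
\]
Let $u$ be the number of positive roots of $\fg$. The Hodge--Tate grading is a Lie algebra grading, so the first sum is at most $[F:\Q]u$. An involution of a semisimple Lie algebra fixes a subspace of dimension at least $u$. As $F$ is totally real, the second sum is at least $[F:\Q]u$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nochar}}
By Propositions~\ref{prop:deform} and \ref{prop:identify} and (P1), the class $x$ deforms in the direction $e\otimes1\in\fg_k$. By Lemma~\ref{lem:adjoint} and purity, $\h^1_g(\Gal_{F,S},\fg_k)=0$. Let $y\in\h^1_f(F,V^*(1))$, and pull it back along the projection $\VV\to V$ which sends $x$ to $c$. Theorem~\ref{thm:descent} gives
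\[
\langle e\,c(g),y(h)\rangle=\langle e\,c(h),y(g)\rangle\qquad(g,h\in\Gal_{F_\infty}).
\]
Since $e\neq0$ and $c\neq0$, Lemma~\ref{lem:linear} shows that $y$ is the image of $c$ under a Galois map $V\to V^*(1)$. As $V\simeq V^*(1)$ is absolutely irreducible, $\h^1_f(F,V)=Lc$.\qed

\end{document}
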